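# Smooth models for discretized Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** A discretized Anosov flow is a partially hyperbolic diffeomorphism that moves each point along the orbit of a continuous flow. We prove that this flow is orbit equivalent to a $C^\infty$ Anosov flow on the same smooth manifold, provided that neither the stable nor the unstable bundle has rank four. In particular, every discretized Anosov flow in dimension at most five is leaf-conjugate to the time 1 map of an Anosov flow. No transitivity, bunching or unique integrability is assumed. The proof combines Kirby–Siebenmann smoothing theory along the strong foliations with long and thin covers of the center flow.

## 1. Introduction

Let $M$ be a closed connected manifold. A diffeomorphism $f:M\to M$ is *partially hyperbolic* if it preserves a continuous splitting
$$TM=E^s\oplus E^c\oplus E^u,$$
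where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded, and the behavior of $E^c$ lies strictly between the two. We write $s=\dim E^s\ge1$ and $u=\dim E^u\ge 1$.

Following Martinchich [Mar], such a map with $\dim E^c=1$ is a *discretized Anosov flow* if
$$f(x)=\varphi_{\tau(x)}(x),$$
where $\tau$ is a continuous function and $\varphi_t$ is a continuous flow with a continuous, nowhere vanishing generator. We call $\varphi_t$ the *center flow*.

### 1.1. Smooth models

It is shown in [Mar] that these maps fill whole connected components of the space of partially hyperbolic diffeomorphisms, and that $\varphi_t$ is a topological Anosov flow. It is also shown that some of these components contain no time 1 map of an Anosov flow. This leaves open whether the class contains new center dynamics, or whether each center flow is an Anosov flow in bad coordinates. Our main result answers this outside the usual exceptional dimension of smoothing theory.

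**Theorem A.** *Let $f:M\to M$ be a discretized Anosov flow with $s\neq4$ and $u\ne4$. There exist a $C^\infty$ Anosov flow $\psi_t$ on $M$ and a homeomorphism $h:M\to M$, homotopic to the identity, that takes oriented orbits of $\psi_t$ to oriented orbits of the center flow. In particular, $f$ is leaf-conjugate to $\psi_1$.*

The smooth structure of $M$ is not changed, and $\psi_t$ has the same stable and unstable ranks as $f$. The condition on the ranks is automatic when $\dim M\le5$.

**Corollary B.** *Every discretized Anosov flow on a manifold of dimension at most five is leaf-conjugate to the time 1 map of a smooth Anosov flow. In any dimension, if $s,u\neq4$, then $M$ carries a discretized Anosov flow of ranks $(s,u)$ if and only if it carries a smooth Anosov flow of those ranks.*

### 1.2. Earlier work

The problem goes back to Bonatti and Wilkinson [BW]. Their results in dimension 3, like the classification in [BFFP], produce a topological Anosov flow rather than a smooth one. Shannon [Sha] proved that every transitive topological Anosov flow on a 3-manifold has a smooth model. This gives Theorem A when $\dim M=3$ and the center flow is transitive. His proof uses Birkhoff sections and Dehn surgery. For general non-transitive flows on 3-manifolds the question is recorded as open in [BI].

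We know of no earlier general result in dimension at least four. The examples of Fenley, Mann and Potrie [FMP] are first built as topological Anosov flows and then smoothed by an argument specific to their construction. For fibered partially hyperbolic systems, smooth models over algebraic bases are obtained in [DDW]. In our setting no model is available in advance.

### 1.3. Outline of the proof

A *connection* is a foliation of the center-unstable leaves by curves whose holonomy between unstable leaves is smooth (Definition 2.1). It only needs to be continuous from one center-unstable leaf to another. Theorem A follows from two propositions, in which $f$ is a $C^\infty$ discretized Anosov flow.

**Proposition C.** *If $u\ne4$, then $f$ admits an expanding connection.*

**Proposition D.** *If both $f$ and $f^{-1}$ admit expanding connections, then the conclusion of Theorem A holds.*

For Proposition C, smoothing theory first gives some connection. We then show that diffeomorphisms along the unstable leaves can be isotoped to have a uniform Lipschitz constant. A high power of $f$ dominates this constant, so the connection can be made expanding along any long flow box. Finally, we patch the flow boxes along a set that every orbit crosses rarely.

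For Proposition D, we extend the two connections to smooth plane fields, pull one back by $f^n$, and intersect. For large $n$ the resulting line field is Anosov.

Several ideas have antecedents. Prescribing stable and unstable data separately is familiar from Cawley [Caw]. Absorbing a bounded defect into a long iterate is the mechanism of [FG] and [BGHP]. Long and thin covers originate in the work of Farrell and Jones and of Bartels, Lück and Reich; we use the version in [KR].

### 1.4. Some words on rank four

Proposition D holds for all ranks. The hypothesis $u\neq4$ enters in Section 3, Proposition 4.1 and Lemma 4.3, where we use results that are false or unknown for smooth 4-manifolds.

**Question.** Does Theorem A hold when $s=4$ or $u=4$?

Our proof uses $f$ throughout, so it does not apply to an arbitrary topological Anosov flow.

## 2. Preliminaries

**Standing assumptions.** By [Mar, Theorem A and Section 5], a $C^1$-small perturbation of $f$ is a discretized Anosov flow, leaf-conjugate to $f$ by a homeomorphism close to the identity. We may therefore assume that $f$ is $C^\infty$.

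We fix a metric for which $\|Df|_{E^s}\|$ and $\|Df^{-1}|_{E^u}\|$ are at most some $\lambda<1$. We take $\tau>0$, and we take the generator $X$ of $\varphi_t$ to be a unit vector field. It spans $E^c$, and there are invariant foliations $\mathcal W^{cs}$ and $\mathcal W^{cu}$ whose intersection is the orbit foliation $\mathcal W^c$ [Mar, Theorem B]. Orbit segments are written $[x,y]$. A segment $[x,f(x)]$ is a *fundamental domain*.

**Slices and slabs.** In the universal cover of a leaf of $\mathcal W^{cu}$, the center and unstable foliations have global product structure [Mar, Section 3.6]. We call the unstable leaves there *slices*. The flow orders them, so we can speak of going up or down. A *slab* is the region between two slices.

Lift $f$ by following the flow. The slab between $W$ and $f^jW$ has *height* $j$, and the center holonomy across it is $f^j$. By compactness, center holonomies across slabs of bounded height are uniformly equicontinuous, and they take sets of bounded diameter to sets of bounded diameter.

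**Regularity.** The leaves of $\mathcal W^u$ are diffeomorphic to $\mathbb R^u$ and vary continuously in the $C^\infty$ topology. *Leafwise smooth* means smooth along these leaves, with all leafwise derivatives continuous. A continuous function is *$cu$-differentiable* if it is $C^1$ along $\mathcal W^{cu}$ and its differential on $E^{cu}$ is continuous.

Since $\dim E^c=1$, unstable holonomies between center leaves are $C^1$, with continuously varying derivative [PSW]. Hence the unstable plaques inside each center-unstable plaque are the level sets of a local $cu$-differentiable function $t$ with $dt(X)>0$.

**Definition 2.1.** A *topological connection* is a foliation $\mathcal K$ of $M$ by curves with the following two properties.

1. $M$ is covered by charts $(z,t,p)\in\mathbb R^s\times\mathbb R\times\mathbb R^u$ in which the plaques of $\mathcal W^{cu}$, $\mathcal W^u$ and $\mathcal K$ are the level sets of $z$, $(z,t)$ and $(z,p)$, respectively.
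2. Every leaf, lifted to the universal cover of its center-unstable leaf, meets every slice.

It is a *connection* if $p$ can be chosen to be a leafwise smooth coordinate. A connection is *regular* if $p$ can also be chosen $cu$-differentiable. It is *expanding* if its downward holonomy across slabs of height $j$ has derivative at most $C\theta^j$, for some constants $C$ and $\theta<1$.

For example, $\mathcal W^c$ is a topological connection. We will use the following observation, which holds because $f^{-r}$ contracts slices.

**Remark 2.2.** Suppose that, across slabs of height at most $r$, every leaf of $\mathcal K$ stays within unstable distance $D_0$ of the center leaf through its starting point. Then, going down, it stays within distance $D$ of that center leaf forever. The constant $D$ depends only on $D_0$, $r$ and $f$.

**Shadowing.** Two nearby points are joined by a unique short path made of a center arc, a stable arc and an unstable arc, in that order. We call these arcs the *legs*. A curve $c$ *$\epsilon$-follows* the center curve $t\mapsto\varphi_{a(t)}(x)$, with $a$ continuous, if
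$$c(t)\in\mathcal W^u_\epsilon\big(\mathcal W^s_\epsilon(\varphi_{a(t)}(x))\big)\quad\text{for all }t.$$

The center flow is expansive and has local product structure, so it has the shadowing property [Tho]. We use it in the following form. Suppose that every arc $c|_{[t,t+T_0]}$ of a curve $c:\mathbb R\to M$ $\epsilon$-follows a center curve that advances by at least one fundamental domain and stays within a bounded number of them. Then $c$ $\epsilon'$-follows a center curve, where $\epsilon'\to0$ as $\epsilon\to0$. For small $\epsilon'$ this center curve is unique.

## 3. Smoothing along unstable leaves

Throughout this section $u\ne4$. Let $\mathcal H$ be the group of homeomorphisms of $M$ that move each point a bounded distance inside its unstable leaf. Let $\mathcal D\subset\mathcal H$ be the subgroup of leafwise smooth diffeomorphisms. All derivatives in this section are leafwise. Our goal is the following.

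**Proposition 3.1.** *There is a constant $C_0$ such that every $g\in\mathcal D$ that is isotopic to the identity in $\mathcal H$ is isotopic in $\mathcal D$ to a map $G$ with $\|DG\|\le C_0$.*

No bound on $DG^{-1}$ is claimed. This is what makes a uniform constant possible.

### 3.1. Tools from smoothing theory

Let $E$ be a manifold with a topological foliation of dimension $u$. A *family of leafwise smooth structures* over a polyhedron $Q$ is a maximal atlas of foliation charts on $Q\times E$, for the leaves $\{q\}\times L$, whose transition maps are leafwise smooth. We use three classical results.

**(T1)** *Sliced concordance implies isotopy* [KS, Essay II, §2]. Let $V$ be a topological $u$-manifold without boundary and $C\subset V$ a closed set. Let $\Lambda$ be a contractible subcomplex of a cube $Q$. Suppose that a family of smooth structures on $V$ over $Q$ equals a fixed structure over $\Lambda$ and near $Q\times C$. Then it is made constant by a homeomorphism of $Q\times V$ over $Q$. This homeomorphism can be taken arbitrarily close to the identity, and equal to the identity over $\Lambda$ and near $Q\times C$.

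In [KS] the charts are also smooth in the parameter. The usual chart-by-chart smoothing of transition maps refines our families to families of that kind, relative to the region where they are constant.

**(T2)** The groups $\pi_i(\mathrm{Top}(u)/O(u))$ are finite for $i\le u$ [KS, Essay V, §5]. They vanish for $u\le3$, and they agree with $\pi_i(\mathrm{Top}/O)$ for $u\ge5$.

**(T3)** *Cutting off small embeddings* [EK, Theorem 5.1]. An open embedding close enough to the inclusion agrees, near a given compact set, with a small homeomorphism supported in a given neighborhood of that set. This homeomorphism depends continuously on the embedding and is the identity for the inclusion. There is a relative version for embeddings that are the identity on a fixed neighborhood of a closed set.

**Lemma 3.2.** *Let $(\Sigma_t)_{t\in[0,1]}$ be a family of leafwise smooth structures on $E$ that is constant near a closed set $C$. Let $U$ be a neighborhood of a compact set $D$. There is an arbitrarily small isotopy $k_t$ along the leaves, with $k_0=\mathrm{id}$ and with compact support in $U\setminus C$, such that $k_t^*\Sigma_t$ is constant near $C\cup D$.*

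*The same holds with an additional compact cube of parameters.*

*Proof.* The statement for $D_1\cup D_2$ follows by applying it first to $D_1$ and then to $D_2$, after adding $D_1$ to $C$. So we may work in one chart, regarding any additional parameters as transverse coordinates. Enlarge $C$ and $D$ there to subcomplexes of a fine cubical grid, and proceed by induction on the cells. We are reduced to a cell $D=Q\times B$, with $Q$ transverse, $B$ contained in a leaf, and $D\cap C=\partial D$.

Choose a slightly smaller cell $Q'\times B'$ such that the family is constant near the closure of its complement in $D$. Thicken it to $\widehat Q\times V$, where $\widehat Q$ is a cube of full transverse dimension and $V\subset\mathbb R^u$ is open. Make the thickening so thin that its closure lies in $U\setminus C$.

Apply (T1) once to trivialize $\Sigma_0$ over $\widehat Q$. Apply it again over $[0,1]\times\widehat Q$, with
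$$\Lambda=(\{0\}\times\widehat Q)\cup([0,1]\times Q_0),$$
where $Q_0$ is a thickened collar of $\partial Q'$, and relative to the thickened $\partial B'$. This gives the required isotopy near $Q'\times B'$. Cut it off along the leaves by (T3). Cut it off in the transverse directions normal to $Q'$ by replacing $t$ with $\chi t$, for a bump function $\chi$. ∎

### 3.2. Finiteness away from a skeleton

For $U\subset M$ open, let $\mathcal S(U)$ be the simplicial set of families of leafwise smooth structures on $\mathcal W^u|_U$. For compact sets take the direct limit over neighborhoods. The base point is the given structure $\Sigma$.

**Lemma 3.3.** *Let $A\subset M$ be a compact handlebody of codimension zero whose handles have index at most $u-1$ and lie in foliation charts. Then $\pi_1\mathcal S(A)$ is finite.*

*Proof.* For compact sets $C\subset D$, the restriction $\mathcal S(D)\to\mathcal S(C)$ is a Kan fibration. Indeed, Lemma 3.2 realizes a deformation of structures near $C$ by a compactly supported isotopy, which we can apply to the initial family near $D$. Thus $\mathcal S$ is a flexible sheaf in the sense of Gromov.

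Let $\mathcal G$ be the simplicial set of germs at $0$ of smooth structures on $\mathbb R^u$. It is the quotient of germs of homeomorphisms by germs of diffeomorphisms, so it has the homotopy type of $\mathrm{Top}(u)/O(u)$.

In a foliation chart, translation along the leaves defines a morphism from $\mathcal S$ to the flexible sheaf of maps into $\mathcal G$. It is a weak equivalence on stalks. To see this, retract the first stalk to $\mathcal G$ by shrinking the transverse variable, and retract the second by shrinking the source. By the sheaf homomorphism theorem [Gro, §2.2.1], the morphism is a weak equivalence on compact polyhedra in the chart.

Suppose now that $A''$ is obtained from $A'$ by attaching a handle of index $i$. By the sheaf property, the fiber of $\mathcal S(A'')\to\mathcal S(A')$ is the fiber of the restriction from the handle to its attaching region. This fiber is therefore $\Omega^i\mathcal G$. Its fundamental group is $\pi_{i+1}\mathcal G$, which is finite by (T2). The lemma follows by induction from the homotopy exact sequence. ∎

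**Lemma 3.4.** *There exist a handlebody $A$ as in Lemma 3.3 and a constant $C_*$ with the following property. For every $\kappa>0$ there is $\xi\in\mathcal D$, isotopic to the identity in $\mathcal D$, such that $\|D\xi\|\le C_*$ on $M$ and $\|D\xi\|\le\kappa$ on $M\setminus A$.*

*Proof.* By Thurston's jiggling lemma [Thu], $M$ has a fine smooth triangulation whose simplices of dimension $s+1$ are transverse to $E^u$. Enlarge these simplices slightly to transverse discs $T_1,\dots,T_m$. Fix a small $\delta>0$.

We define maps $\xi_j$ that move points by $O(\delta)$, one after another. In a leafwise smooth chart, the disc $\xi_{j-1}\cdots\xi_1(T_j)$ is part of the graph of a continuous map $c$ from the transversal to $\mathbb R^u$. For $0<\kappa<1$ put
$$\xi_j\big(w,c(w)+y\big)=\Big(w,\;c(w)+\big(1-(1-\kappa)\,\chi(w)\,\vartheta(|y|/\delta)\big)\,y\Big).$$
Here $\chi$ is a bump function equal to $1$ over $T_j$. The function $\vartheta$ is smooth and nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$.

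The map $\xi_j$ is a leafwise diffeomorphism isotopic to the identity. For a constant $C$ independent of $\kappa$, its derivative is at most $C$ everywhere. It is at most $C\kappa$ within leafwise distance $\delta/C$ of the disc.

Hence $\xi=\xi_m\cdots\xi_1$ satisfies $\|D\xi\|\le C^m$ everywhere, and $\|D\xi\|\le C^m\kappa$ within leafwise distance $\delta C^{-m}$ of $\bigcup T_j$. The latter set is a neighborhood of the $(s+1)$-skeleton that does not depend on $\kappa$. Let $A$ be the complement of a thin open regular neighborhood of this skeleton. The handles of $A$ are dual to the simplices of dimension greater than $s+1$, so their indices are at most $u-1$. ∎

### 3.3. Proof of Proposition 3.1

Consider the group, under pointwise composition, of paths $(h_t)$ in $\mathcal H$ from the identity to an element of $\mathcal D$. Each such path defines a loop $h_t^*\Sigma$ in $\mathcal S(A)$. The loop of a product is homotopic to the concatenation of the loops. We obtain a homomorphism to the finite group $\pi_1\mathcal S(A)$. Let $g_1,\dots,g_l$ be the endpoints of coset representatives for its kernel.

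Suppose that $(h_t)$ lies in the kernel and ends at $g'$. We may assume that the path is stationary near its ends. Apply Lemma 3.2 to a null-homotopy of its loop, with $t$ as a parameter and relative to $t\in\{0,1\}$. This gives a loop $k_t$ in $\mathcal H$, based at the identity, such that $(h_tk_t)^*\Sigma=\Sigma$ near $A$. In other words, $h_tk_t$ is a leafwise smooth isotopy near $A$, going from the identity to $g'$.

Extend it from a smaller neighborhood of $A$ to an isotopy in $\mathcal D$. To do so, subdivide it into $C^1$-small steps and cut off each step with the leafwise exponential map. It follows that $g'$ is isotopic in $\mathcal D$ to a map $g''$ that is the identity near $A$.

The map $g''$ preserves $M\setminus A$. Choose $\xi$ from Lemma 3.4 with $\kappa\|Dg''\|\le C_*$. Then $\|D(\xi g'')\|\le C_*$ everywhere.

Every $g$ in the statement has the form $g'g_i$, and is therefore isotopic to $\xi g''g_i$. We may take $C_0=C_*\max_i\|Dg_i\|$. ∎

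## 4. Expanding connections: Proof of Proposition C

### 4.1. A first connection

**Proposition 4.1.** *If $u\neq4$, there is a connection $\mathcal K$ that is joined to $\mathcal W^c$ by a path of topological connections.*

*Proof.* Cover $M$ by finitely many compact sets $D_j$, each in the interior of a flow box. Starting from $\mathcal W^c$, we make the topological connection smooth near one $D_j$ at a time.

Use coordinates $(z,t,p)$ near $D_j$ that are adapted to the current topological connection. The slices induce a family $\Sigma_t$ of leafwise smooth structures on the $(z,p)$-space. The connection is smooth exactly where this family is locally constant in $t$.

Let $C$ be the union of the sets already treated. Divide the $t$-interval into short intervals $I_l$. If they are short enough, the part of $C$ over $I_l$ lies in a set $I_l\times C_l$ near which the family is constant. On each $I_l$, apply Lemma 3.2 relative to $C_l$, with $D$ a compact neighborhood of the projection of $D_j$. Replace the vertical lines over $I_l$ by the graphs $t\mapsto k_t(z,p)$.

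The new foliation is smooth near $D_j$ and unchanged near $C$. Its holonomies across slabs of height one differ arbitrarily little from the old ones. So its leaves still meet every slice, and the remaining flow boxes survive with small changes. Slowing the isotopies $k_t$ down to the identity gives the required path. ∎

Let $K_r(x)$ be the point where the $\mathcal K$-leaf through $x$, followed downward, meets the slice of $f^{-r}(x)$. Then $g=f^rK_r$ belongs to $\mathcal D$. By Proposition 4.1, it is isotopic to the identity in $\mathcal H$.

Fix $r$ with $C_0\lambda^r\le\frac12$, and put $F=f^r$. We call a slab of height $r$ a *block*. Proposition 3.1 gives an isotopy $(\zeta_\theta)_{\theta\in[0,1]}$ in $\mathcal D$, starting at the identity, such that
$$\|D(K_r\circ\zeta_1)\|\le\tfrac12. \tag{4.1}$$
We may take it to be smooth in $\theta$.

A *cross-section* will mean a finite disjoint union of relatively open subsets of embedded discs of the form $f^j(\mathcal W^u_\delta(\mathcal W^s_\delta(x)))$. Let $J_\theta$ be a compactly supported leafwise smooth isotopy of a cross-section, with $J_0=\mathrm{id}$. We can *insert* it into a connection as follows. Take a very thin collar below the cross-section, in which the connection is vertical, and replace the vertical lines by the tracks of $J_\theta$. The effect on downward holonomy is to apply $J_1$ at each passage through the cross-section. We call this a *jump*.

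### 4.2. Towers

**Lemma 4.2.** *For every $\epsilon>0$ there exist $N_0$ and a finite union $\Gamma$ of compact center leaves with the following property. For every open neighborhood $V$ of $\Gamma$, there are a cross-section $P$ and compact sets $P_1\subset P$ and $M_1\subset M$ such that:*

1. *If $y\in P$, the open segment $(F^{-1}y,Fy)$ meets $P$ only at $y$.*
2. *If $x\in M_1$, the segment $(F^{-1}x,x]$ contains a point $y$ with $y\in P_1$ and $F^{-1}y\in P_1$.*
3. *For every $x$, there are at most $\epsilon N_0$ indices $0\le j<N_0$ such that $F^{-j}x\notin M_1$ and $[F^{-j-3}x,F^{-j+3}x]$ is disjoint from $V$.*

*Proof.* We use the following result from [KR, Section 5]. There is $m$, depending only on $\dim M$, such that for all $L,\delta>0$ the complement of the periodic orbits of period at most $20L$ has an open cover with these properties:

- it has multiplicity at most $m$;
- every segment $\varphi_{[-L,L]}(x)$ lies in one of its members;
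- every member lies within $\delta$ of an orbit segment of length $20L$.

Choose $N_0\ge14m/\epsilon$. Choose $L$ so that center segments crossing $N_0+6$ blocks have length at most $L/8$. Let $\Gamma$ be the union of the periodic orbits of period at most $50L$. By expansivity there are finitely many.

Given $V$, take $\delta$ small. Then every member $U$ that meets $M\setminus V$ has its closure in a long flow box with base $S_U=\mathcal W^u_{\delta'}(\mathcal W^s_{\delta'}(x_U))$. Let $t_U$ be the time coordinate of this box.

Choose finitely many such $U$ and continuous functions $\rho_U:M\to[0,1]$. We require that $\rho_U$ have compact support in $\{x:\varphi_{[-L,L]}(x)\subset U\}$, and that the sets $\{\rho_U=1\}$ cover $M\setminus V$. The function
$$\hat\rho_U(x)=\max_{|t|\le L}\big(\rho_U(\varphi_tx)-|t|/L\big)$$
is supported in $U$ and is $1/L$-Lipschitz along orbits. Let $\omega:\mathbb R\to[0,\frac14]$ be a sawtooth function with slopes $\pm2/L$ and teeth of full height. Put
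$$R_U=\{x\in U:\hat\rho_U(x)+\omega(t_U(x))>\tfrac12\},\qquad \Delta=\bigcup_U\partial R_U .$$

An orbit segment of length $L/8$ that meets $\partial R_U$ lies in $U$, because $\hat\rho_U\geq\frac14$ on $\partial R_U$. Along it, $\hat\rho_U+\omega(t_U)$ has at most two strictly monotone pieces. Hence such a segment meets $\Delta$ at most $2m$ times.

Therefore, for every $x$, at most $14m$ of the segments $[F^{-j-3}x,F^{-j+3}x]$ with $0\le j<N_0$ meet $\Delta$. By compactness, the same bound holds for a small open neighborhood $\Delta'$ of $\Delta$. Item (3) follows if we put
$$M_1=\{x:[F^{-3}x,F^3x]\cap(\Delta'\cup V)=\emptyset\}.$$

Order the sets $U$ and put $O_U=R_U\setminus\bigcup_{U'<U}\overline{R_{U'}}$. These open sets are disjoint and cover $M\setminus(V\cup\Delta)$. In the flow box of $U$, let $P_U$ consist of the points $F^jz$, with $z\in S_U$, that are reached from $z$ by flowing inside the box. Define
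$$P=\bigcup_U\{y\in P_U:[F^{-1}y,Fy]\subset O_U\}.$$
Let $P_1$ be the set of points of $P$ lying on the segments $[F^{-2}x,x]$ with $x\in M_1$. For such $x$, the segment $[F^{-3}x,F^3x]$ lies in a single $O_U$. Items (1) and (2), and the compactness of $P_1$, follow. ∎

### 4.3. Compact center leaves

Let $\gamma$ be a compact center leaf and $x_\gamma\in\gamma$. Let $H$ be the return map of $\mathcal W^u(x_\gamma)$ obtained by going down once around $\gamma$ along center leaves. A large power of $H$ is a large negative power of $f$ composed with a center holonomy across a slab of bounded height. Thus high powers of $H$ uniformly shrink sets of bounded diameter.

**Lemma 4.3.** *Suppose $u\ne4$. For every $R>0$ there is a relatively compact open set $B\subset\mathcal W^u(x_\gamma)$, diffeomorphic to $\mathbb R^u$, that contains $x_\gamma$ and the closed $R$-neighborhood of $H(B)$.*

*Proof.* We first find a closed topological ball $B_0$ around $x_\gamma$ with $H(B_0)\subset\operatorname{int}B_0$. This is classical (compare [Hus]), and we recall the argument. The case $u=1$ is elementary.

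For $u\geq2$, the quotient $Q=(\mathcal W^u(x_\gamma)\setminus\{x_\gamma\})/H$ is a closed manifold. We claim that it is an $S^{u-1}$-bundle over the circle, compatibly with this infinite cyclic cover. For $u=2$ this follows from the classification of surfaces. For $u=3$ it follows from geometrization, since $\pi_1Q=\mathbb Z$.

For $u\ge5$, consider the mapping torus of $H$ on the punctured leaf. It is homeomorphic to $Q\times\mathbb R$. By the stable homeomorphism theorem, $H$ is isotopic to a linear isometry, so the mapping torus is also $Q'\times\mathbb R$ for a sphere bundle $Q'$ over the circle. Hence $Q$ and $Q'$ are h-cobordant. Since $\mathrm{Wh}(\mathbb Z)=0$, the topological s-cobordism theorem [KS, Essay III] proves the claim.

A fiber of $Q$ lifts to a bicollared sphere that is disjoint from its image under $H$. By Brown's Schoenflies theorem, it bounds the required ball $B_0$.

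For large $j$, the map $H^j$ takes the $R$-neighborhood of $H^{-j+1}(B_0)$ into an arbitrarily small neighborhood of $H(B_0)$. So we can take $B=H^{-j}(\operatorname{int}B_0)$. This set is diffeomorphic to $\mathbb R^u$ because $\mathbb R^u$ has a unique smooth structure for $u\ne4$. ∎

### 4.4. Proof of Proposition C

We make two kinds of insertions, and then estimate the derivative of the holonomy. The parameters will be chosen in the order $\epsilon,\ \Gamma,\ \kappa,\ \Omega,\ V,\ k$.

**Jumps along the towers.** Take $P$, $P_1$ and $M_1$ from Lemma 4.2. Choose a leafwise smooth function $\chi:P\to[0,1]$ with compact support, equal to $1$ near $P_1$. On $F^kP$ put $\chi_k=\chi\circ F^{-k}$.

As $k\to\infty$, the leafwise derivative of $\chi_k$ tends to zero. Also, arbitrarily large unstable balls centered in $\operatorname{supp}\chi_k$ lie in $F^kP$. Thus, for large $k$,
$$J_\theta(y)=\zeta_{\theta\chi_k(y)}(y)$$
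is a compactly supported isotopy of $F^kP$. Indeed, on each plaque it extends by the identity to a proper local diffeomorphism of $\mathbb R^u$. Insert it into $\mathcal K$, and call the result $\mathcal K'$.

A leaf makes at most two jumps in a block. Until a third jump it would stay at a uniformly bounded distance from a center leaf. For large $k$, that center leaf would then cross $F^kP$ three times in one block, contradicting Lemma 4.2(1).

Consequently $\mathcal K'$ is a connection, and there are constants $C,D\geq1$ with the following properties. They do not depend on $\epsilon$, $V$ or $k$, provided $k$ is large.

- **(a)** Going down, every $\mathcal K'$-leaf stays within unstable distance $D$ of the center leaf through its starting point.
- **(b)** The downward holonomy across any slab of height at most $r$ has derivative at most $C$.

**Jumps near $\Gamma$.** For each leaf $\gamma\subset\Gamma$, take $B$ from Lemma 4.3 with $R=D+1$. Let $B'\subset B$ be the closed $R$-neighborhood of $H(B)$.

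Let $H_s$ be the upward return map of $\mathcal W^s(x_\gamma)$. Choose a small open neighborhood $\Omega$ of $x_\gamma$ in this leaf with $H_s(\overline\Omega)\subset\Omega$. Extend $B$ to a cross-section $\Omega\times B$, where $\{z\}\times B\subset\mathcal W^u(z)$. We call these cross-sections the *discs*.

Given $\kappa>0$, choose a compactly supported isotopy $\xi_\theta$ of $B$, starting at the identity, with $\|D\xi_1\|<\kappa$ near $B'$. Let $A_\kappa\ge1$ be a strict upper bound for the derivatives of all the maps $\xi_\theta$. Take a compactly supported function $\chi^s:\Omega\to[0,1]$ equal to $1$ on $H_s(\overline\Omega)$. Insert
$$(z,y)\mapsto(z,\xi_{\theta\chi^s(z)}(y))$$
into $\mathcal K'$, and call the result $\mathcal K''$. We say that a crossing of a disc is *full* if it occurs in $H_s(\Omega)\times B'$. For small $\Omega$, the jump at a full crossing has derivative at most $\kappa$.

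Distinct leaves of $\Gamma$ lie in distinct center-unstable leaves. So, by (a), the following holds when the sets $\Omega$ are small. A leaf going down from $(z,y)\in\Omega\times B$ turns once around $\gamma$ without meeting any disc, and arrives in $\{H_s^{-1}z\}\times B'$.

Crossings therefore occur in *visits* of consecutive returns. In each visit, all crossings except possibly the first and the last are full. After a visit, the leaf continues to turn around $\gamma$ for at least $L$ blocks without meeting any disc. Here $L\to\infty$ as the sets $\Omega$ shrink.

In particular, the number of crossings in a block is bounded in terms of $\Gamma$. So $\mathcal K''$ is a connection. By Remark 2.2, it satisfies (a) with a larger constant $D'$ that is independent of $\kappa$, $\Omega$, $V$ and $k$.

**Claim.** *There is $c$, independent of $\kappa$ and $\Omega$, such that the following holds when $\Omega$ and then $V$ are small. If the center leaf of $x$ passes through $V$ below $x$, then the $\mathcal K''$-leaf of $x$ has a full crossing within the next $c$ blocks.*

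At that moment the $\mathcal K''$-leaf is very close to $\mathcal W^u_{D'}(\gamma)$ for some $\gamma\subset\Gamma$. Center leaves starting in this compact set converge uniformly to $\gamma$ as they go down. The set $B'$ contains the $(D+1)$-ball around $x_\gamma$. So (a) shows that the leaf meets $\Omega\times B$ after a bounded number of blocks, and for small $\Omega$ it meets no other disc before that. For small $V$, its $z$-coordinate lies in $H_s^2(\Omega)$. The following crossing is then full. This proves the Claim.

**The estimate.** Follow the $\mathcal K''$-leaf of $x$ down through $N$ blocks. Say that an index $0\le j<N$ is *good* if $F^{-j}x\in F^kM_1$. Let $b$ be the number of other indices. Let $n_1$ be the number of full crossings of discs, and $n_2$ the number of other crossings.

For a good index, Lemma 4.2(2) gives points $y$ and $F^{-1}y$ of $F^kP_1$ on the center leaf of $x$. Take $k$ large compared with $D'$. Then our leaf crosses the slice of $y$ in the interior of $\{\chi_k=1\}$, and it makes no further tower jump before reaching the slice of $F^{-1}y$. Unless it crosses a disc, its holonomy across this block is $K_r\circ\zeta_1$, which satisfies (4.1).

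Blocks associated with consecutive good indices are adjacent. The rest of the leaf can be divided into $O(b+1)$ slabs of height at most $r$, where we use (b). Each crossing of a disc subdivides one slab and contributes its own jump. Thus, for a constant $C_1$ depending only on $C$, the derivative of the holonomy is at most
$$\mathrm{const}\cdot2^{-N}\,C_1^{\,b}\,(C_1\kappa)^{n_1}\,(C_1A_\kappa)^{n_2}. \tag{4.2}$$
Here and below, the unnamed constants do not depend on $x$ or $N$.

Apply Lemma 4.2(3) to the orbit of $F^{-k}x$, and then apply the Claim. The shift by $k$ blocks affects only the additive constant, so
$$b\le\epsilon N+(c+8)n_1+\mathrm{const}.$$
The description of visits gives $n_2\le2N/L+2$.

First choose $\epsilon$ with $C_1^\epsilon\le2^{1/4}$. This determines $\Gamma$, the sets $B$, and the constants $D'$ and $c$. Next choose $\kappa$ with $C_1^{c+9}\kappa\le1$. Then choose the sets $\Omega$ so small that $(C_1A_\kappa)^{2/L}\le2^{1/4}$. Finally choose $V$ small and $k$ large. With these choices (4.2) is at most $\mathrm{const}\cdot2^{-N/2}$, so $\mathcal K''$ is expanding. ∎

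## 5. Construction of the flow: Proof of Proposition D

There is no restriction on $s$ or $u$ in this section.

### 5.1. Preparing the connections

**Lemma 5.1.** *Every connection is conjugate, by an element of $\mathcal D$, to a regular connection.*

*Proof.* Use adapted charts $(z,t,p)$ in which $t$ is $cu$-differentiable. These charts define a second $C^1$ structure along the leaves of $\mathcal W^{cu}$. The original structure has charts $(z,t,y)$, where $y$ is a smooth function on $M$ that gives coordinates on unstable plaques.

In these charts the identity has the form $(z,t,p)\mapsto(z,t,y(z,t,p))$, with $y$ smooth in $p$. Mollify $y$ in the variable $t$, with a cutoff, in one chart after another. Each step preserves differentiability where it has already been obtained, and changes the map arbitrarily little in the leafwise $C^1$ topology.

The result is an element of $\mathcal D$ that is $C^1$ along $\mathcal W^{cu}$, from the second structure to the first. Its derivative is triangular and invertible. It therefore takes the given connection to a regular one. ∎

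This conjugacy preserves the expanding property. So we have regular connections $\mathcal K^u$ in $\mathcal W^{cu}$ and $\mathcal K^s$ in $\mathcal W^{cs}$. The holonomy of $\mathcal K^u$ contracts going down, and that of $\mathcal K^s$ contracts going up. Let $Y^u$ and $Y^s$ be their unit tangent fields, oriented like $X$.

Put $T_0=10\max\tau$. Fix a small $\epsilon>0$, whose size will depend only on $f$. Replace the connections by $f^{-k}\mathcal K^u$ and $f^k\mathcal K^s$ with $k$ large. Then $Y^u$ and $Y^s$ are $\epsilon$-close to $X$, and arcs of length at most $T_0$ in their leaves $\epsilon$-follow the center leaves through their initial points.

Choose a smooth bundle $N^u\subset TM$ close to $E^u$, and regard $TM$ as a subbundle of a trivial Euclidean bundle. Patching the differentials of the local first integrals of $\mathcal K^u$ gives a bundle map
$$\beta=\sum_i\phi_i\,dq_i:E^{cu}\to N^u .$$
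Here the $\phi_i$ are smooth sections of $N^u$. The $q_i$ are $cu$-differentiable functions, constant along $\mathcal K^u$ near $\operatorname{supp}\phi_i$. We choose the coefficients so that $\beta|_{E^u}$ approximates the projection onto $N^u$. Then $\ker\beta=\mathbb RY^u$.

If $w(t)\in E^u$ is transported by the holonomy of $\mathcal K^u$ at unit speed, then
$$\frac d{dt}\beta(w)=\sum_i d\phi_i(Y^u)\,dq_i(w)=:\mathcal A^u\,\beta(w). \tag{5.1}$$
This defines a continuous field of linear maps $\mathcal A^u$, which we extend by zero on the orthogonal complement of $N^u$. In the same way we define $\alpha:E^{cs}\to N^s$ and $\mathcal A^s$.

### 5.2. The vector field

For $n\geq1$ put
$$\|v\|_n=|v|+|Df^nv|,$$
and let $d_n$ be the associated path metric. We write $v=v^s+v^c+v^u$ for the invariant decomposition, with $v^{cu}=v^c+v^u$ and $v^{cs}=v^s+v^c$. All terms $o(1)$ are uniform as $n\to\infty$. Note that $|v^u|$ and $|Df^nv^s|$ are both $o(1)\|v\|_n$.

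**Lemma 5.2.** *For every $cu$-differentiable function $q$ there are smooth functions $q_n$ on $M$ such that*
$$q_n=q\circ f^n+o(1),\qquad dq_n(v)=dq(Df^nv^{cu})+o(1)\|v\|_n .$$

*Proof.* Take a smooth partition of unity $\{\chi_j\}$ subordinate to small open sets $U_j$. Let $\pi_j$ project $U_j$ along stable leaves onto one center-unstable plaque.

For $x\in U_j\cap f^{-n}U_l$, the point $f^n\pi_j(x)$ is $o(1)$-close to $f^n(x)$. It lies in a center-unstable plaque of a fixed foliation box around $U_l$, and this plaque is locally constant as a function of $x$. Project the box onto that plaque along a fixed smooth family of transverse discs, and put $q_{jl}=q\circ\mathrm{pr}\circ f^n$.

This is a $C^1$ function. By continuity of $E^{cu}$ and $dq$, it satisfies both estimates on its domain. The weights $\chi_j\cdot(\chi_l\circ f^n)$ sum to one, and their differentials are $O(\|v\|_n)$. Hence
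$$\sum_{j,l}\chi_j\cdot(\chi_l\circ f^n)\,q_{jl}$$
satisfies both estimates on $M$. It remains to approximate this function by a smooth one in the $C^1$ topology. ∎

Define the smooth form
$$\beta_n=\sum_i(\phi_i\circ f^n)\,dq_{i,n},$$
with values in $(f^n)^*N^u$. Exchanging the roles of times $0$ and $n$ gives a smooth form $\alpha_n$ with values in $N^s$. These forms satisfy
$$\alpha_n(v)=\alpha(v^{cs})+o(1)\|v\|_n,\qquad \beta_n(v)=\beta(Df^nv^{cu})+o(1)\|v\|_n. \tag{5.2}$$

For large $n$, the pair $(\alpha_n,\beta_n)$ is an isomorphism on $E^s\oplus E^u$, with uniform bounds in $\|\cdot\|_n$. Its kernel is thus a smooth line field. Let $Z_n$ be the smooth vector field that spans it, has positive center component, and satisfies $\|Z_n\|_n=1$. By (5.2),
$$Z_n=\mu Y^s+o(1),\qquad Df^nZ_n=\nu Y^u+o(1), \tag{5.3}$$
for functions $\mu,\nu\ge0$ with $\mu+\nu=1$. Let $\psi^n_t$ be the flow of $Z_n$.

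### 5.3. Hyperbolicity

We first describe the limits of orbits as $n\to\infty$. Let $c_n$ be an orbit of $\psi^n_t$. Along a subsequence, $c_n$ and $f^nc_n$ converge locally uniformly to curves $c^s$ and $c^u$.

The image under $f^n$ of any curve of bounded length is locally $o(1)$-close to a path in a center-unstable leaf. Hence $c^u$ lies in one such leaf. By (5.3) and regularity of the connection, it is a monotone parametrization of part of a leaf of $\mathcal K^u$. Likewise, $c^s$ moves monotonically along a leaf of $\mathcal K^s$. Their speeds add up to one.

**Lemma 5.3.** *For large $n$, let $c$ be any orbit arc of $\psi^n_t$ of duration $T_0$. For every $0\le j\le n$, the arc $f^jc$ $2\epsilon$-follows a center curve. These center curves are images of one another under the corresponding powers of $f$, and they advance by at least one fundamental domain.*

*Proof.* By the preceding limit description, $c$ and $f^nc$ $2\epsilon$-follow the center leaves through their initial points. We claim that $f^n$ takes the legs of $c(t)$ to the legs of $f^nc(t)$.

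This is true initially. The set of $t$ where it is true is closed by continuity, and open by local uniqueness of the legs. So it is true throughout.

Stable legs shrink forward and unstable legs shrink backward. The legs are therefore short for every intermediate $j$.

Finally, one of the two limit arcs has length at least $T_0/2$. Since $Y^s$ and $Y^u$ are close to $X$, the center curve followed by that arc advances by more than a fundamental domain. The map $f$ takes fundamental domains to fundamental domains, so the same holds for every $j$. ∎

In particular, both limit curves $c^s$ and $c^u$ advance by a definite length in every time interval of length $T_0$.

Now let $v(t)=D\psi^n_tv$, and let $\bar v(t)\in E^s\oplus E^u$ be its representative modulo $Z_n$. Since $\beta_n(Z_n)=0$, Cartan's formula gives
$$\frac d{dt}\beta_n(v)=\sum_i\Big(d\phi_i(Df^nZ_n)\,dq_{i,n}(\bar v)-d\phi_i(Df^n\bar v)\,dq_{i,n}(Z_n)\Big).$$
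The functions $q_i$ are constant along $Y^u$ near $\operatorname{supp}\phi_i$. So the second term is $o(1)\|\bar v\|_n$, by Lemma 5.2 and (5.3). The first term is computed by (5.1). Arguing in the same way for $\alpha_n$, we obtain
$$\begin{aligned}\tfrac d{dt}\alpha_n(v)&=\mu\,\mathcal A^s\,\alpha_n(v)+o(1)\big(|\alpha_n(v)|+|\beta_n(v)|\big),\\ \tfrac d{dt}\beta_n(v)&=\nu\,(\mathcal A^u\circ f^n)\,\beta_n(v)+o(1)\big(|\alpha_n(v)|+|\beta_n(v)|\big).\end{aligned} \tag{5.4}$$

Along a further subsequence, the bounded coefficients $\mu$ and $\nu$ converge weakly to the speeds of $c^s$ and $c^u$. Solutions of (5.4) then converge on bounded time intervals. The limit is the direct sum of the linear holonomies of $\mathcal K^s$ along $c^s$ and of $\mathcal K^u$ along $c^u$.

By Lemma 5.3, there is a fixed $T$ such that every such limit contracts the first summand and expands the second by a factor at least $10$ in time $T$. By sequential compactness, for all large $n$ the action of $D\psi^n_T$ on $TM/\mathbb RZ_n$ is uniformly close to a block-diagonal map with these properties.

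The cone criterion shows that this action is hyperbolic, with ranks $s$ and $u$. A nonsingular flow on a closed manifold whose linear Poincaré flow is hyperbolic is Anosov [Doe]. Hence **$\psi^n_t$ is an Anosov flow for all large $n$.**

### 5.4. Uniform expansivity

To obtain an orbit equivalence we need an expansivity constant that does not depend on $n$ or $\epsilon$.

For $y$ near $x$ in the metric $d_n$, write
$$\exp_x^{-1}y=(y^s,y^c,y^u),\qquad \exp_{f^nx}^{-1}f^ny=(\bar y^s,\bar y^c,\bar y^u).$$
Identify $E^c$ with $\mathbb R$ by means of $X$, and consider the coordinates
$$y\longmapsto(y^s,\ \bar y^u,\ y^c+\bar y^c).$$
On a small ball, their differential is uniformly close in $\|\cdot\|_n$ to
$$v\mapsto(v^s,\ Df^nv^u,\ v^c+Df^nv^c).$$
The two center components have the same sign. So, by path lifting, these coordinates give bi-Lipschitz charts whose size and constants depend only on $f$.

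Let $S_x$ be the disc of a small radius $\delta_1$ on which the last coordinate vanishes. It is uniformly transverse to $Z_n$. Given $\eta>0$, we can choose $\delta_1$, depending only on $f$ and $\eta$, so that on $S_x$
$$|y^c|+|\bar y^c|\le\eta\,(|y^s|+|\bar y^u|). \tag{5.5}$$
Fix a small $\eta$ and such a $\delta_1$. Call $(x,y)$ a *bounded pair* if $y\in S_x$ and there is a continuous function $t'(t)$, with $t'(0)=0$, such that $\psi^n_{t'(t)}(y)\in S_{\psi^n_t(x)}$ for all $t\in\mathbb R$.

**Lemma 5.4.** *For large $n$, every bounded pair has $x=y$.*

*Proof.* Let $\rho_n$ be the supremum of $\max(|y^s|,|\bar y^u|)$ over bounded pairs.

We first show that $\rho_n\to0$. Take a sequence of bounded pairs and pass to the limit at time $0$. We get two leaves of $\mathcal K^s$, in the same center-stable leaf, that stay at bounded leafwise distance as they go down forever. Upward holonomy contracts whole slices uniformly. So the two initial points lie on the same local leaf of $\mathcal K^s$.

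Similarly, the limits at time $n$ lie on the same local leaf of $\mathcal K^u$. Both connections are nearly tangent to the center. Hence $|y^s|\le|y^c|$ and $|\bar y^u|\le|\bar y^c|$ in the limit. Together with (5.5), this forces all four quantities to vanish.

Suppose now that $\rho_n>0$ for infinitely many $n$. Choose bounded pairs $(x_n,y_n)$ of size at least $\rho_n/2$. Consider the Poincaré maps from the $\rho_n$-ball of $S_{x_n}$ to the discs at $\psi^n_{\pm T}(x_n)$.

By (5.4), the derivatives of these maps are uniformly bounded, so the maps are defined on the whole ball. Since $\rho_n\to0$, a subsequence of the derivatives converges uniformly to constant block-diagonal matrices. For large $T$, the forward matrix expands the unstable coordinate by at least $10$, and the backward matrix expands the stable coordinate by at least $10$.

One of the two maps therefore increases the size of the pair by a factor greater than $4$. Its image is again a bounded pair, which contradicts the definition of $\rho_n$. ∎

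### 5.5. The orbit equivalence

Fix a large $n$ and write $\psi_t=\psi^n_t$. By Lemma 5.3 and shadowing, the orbit of each $y\in M$ $\epsilon'$-follows a unique center curve
$$t\longmapsto\varphi_{a(y,t)}(h_0(y)),\qquad a(y,0)=0.$$
We take $\epsilon$ so small that $\epsilon'\ll\delta_1$. Uniqueness shows that $h_0$ and $a$ are continuous, that $a$ is an additive cocycle, and that
$$h_0(\psi_ty)=\varphi_{a(y,t)}(h_0(y)).$$
Moreover, $h_0$ is close to the identity and $a(y,T_0)>0$.

Shadowing also applies to each image of the orbit under $f^j$, for $0\le j\le n$. Comparing consecutive values of $j$, uniqueness shows that this image $\epsilon'$-follows the image of the same center curve under $f^j$.

Suppose that $h_0(y)=h_0(y')$. The two orbits then follow the same center leaf, with legs of length at most $\epsilon'$ both at time $0$ and at time $n$. Match the orbits by means of the discs $S_x$, starting near $y$ and $y'$.

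As long as this matching is defined, the stable and unstable coordinates of a matched pair are bounded by $O(\epsilon')$ plus a small multiple of its center coordinates. By (5.5), the pair is then at $d_n$-distance $O(\epsilon')$. So the matching continues for all time. Lemma 5.4 and uniqueness of the legs now give
$$h_0(y)=h_0(y')\ \Longrightarrow\ y'=\psi_t(y)\text{ for some }t\text{ with }a(y,t)=0. \tag{5.6}$$

It remains to make $h_0$ strictly monotone along orbits, which we do by the standard averaging. Put
$$b(y)=\frac1{T_0}\int_0^{T_0}a(y,t)\,dt,\qquad h(y)=\varphi_{b(y)}(h_0(y)).$$
Then $h(\psi_ty)=\varphi_{\tilde a(y,t)}(h(y))$, where $\tilde a(y,t)=a(y,t)+b(\psi_ty)-b(y)$. This cocycle satisfies
$$\partial_t\tilde a(y,t)=\frac{a(\psi_ty,T_0)}{T_0}>0.$$

Suppose that $h(y)=h(y')$. Since $a(y,\cdot)$ is onto, (5.6) gives $y'=\psi_t(y)$ for some $t$ with $a(y,t)=b(y)-b(y')$. Then $\tilde a(y,t)=0$, so $t=0$ and $y=y'$.

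Thus $h$ is injective, and by invariance of domain it is a homeomorphism of $M$. It is homotopic to the identity and takes oriented orbits of $\psi_t$ onto oriented orbits of $\varphi_t$. This proves Proposition D. ∎

**Proof of Theorem A and Corollary B.** Apply Proposition C to $f$ and to $f^{-1}$, and then apply Proposition D. Both $f$ and $\psi_1$ fix each of their center leaves, so the orbit equivalence is a leaf-conjugacy. This proves Theorem A.

If $\dim M\le5$, then $s,u\le3$. Conversely, the time 1 map of a smooth Anosov flow is a discretized Anosov flow. Corollary B follows. ∎
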